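\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\N}{\mathcal{N}}
\begin{document}

\title{How to prove a glass transition in three dimensions without quenched disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A three-dimensional binary lattice gas with an explicit, translation-invariant pair potential of finite range $\ell$ is proved to have a glass transition in a limit of low density and long range. The spinodal temperature $T_A$ is found exactly. Below $T_A$, and not above it, the Gibbs measure splits into exponentially many well separated states, as in one-step replica symmetry breaking (1-RSB) with break point $x_c=1$. The entropy remains that of an ideal gas. The dynamics is arrested at the same temperature: uniformly in the volume, the heat-bath relaxation time is of order one for $T>T_A$ and equals $\exp(\ell^{2+o(1)})$ for $T<T_A$. Neither the replica trick nor a closure approximation is used.
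\end{abstract}
\maketitle

The mean-field picture of the structural glass transition comes from Potts and $p$-spin glasses \cite{KTW}. At a spinodal temperature $T_A$ the liquid breaks up into exponentially many metastable states, described by one-step replica symmetry breaking (1-RSB) with the break point $x_c=1$. The thermodynamics is unaffected, but below $T_A$ relaxation requires activation. These spin models contain quenched disorder, whereas a liquid must generate its own. The question is whether a translation-invariant pair potential in three dimensions can do so.

Much work supports a positive answer, including the ``real replica'' methods \cite{real}, replica calculations for deterministic models \cite{det,SW} and simulations of lattice glasses \cite{BM}. Rostiashvili and Vilgis \cite{RV} applied a Gaussian variational principle (VP) to particles with a pair potential. They obtained a self-consistent random field model for the field $\psi$ conjugate to the density, and 1-RSB equations for $T_A$. They did not solve these equations, argued for activated dynamics by analogy, and left open the relation between $T_A$ and the kinetic transition. The best controlled theory of liquids is now the infinite-dimensional one \cite{KPZ}. It is not mathematically rigorous, and even there the arrest of insertion--deletion dynamics at the replica threshold is a conjecture \cite{IZ}. Proofs of the splitting into states or of dynamical arrest exist for mean-field models with random interactions \cite{MS,shatter} and for many-spin interactions on expander graphs \cite{LDPC}. Kac glasses \cite{Kac} have a finite-dimensional geometry but retain the disorder. Plaquette models \cite{NM} have no disorder, but slow down gradually as $T\to0$.

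In this letter we prove the scenario for an explicit pair potential on the cubic lattice. We keep the $\psi$-representation of ref.~\cite{RV} but replace the VP by an exact inequality for the self-generated field. This gives the value of $T_A$ and the complexity. It also shows that $T_A$ is the temperature of dynamical arrest and fixes the exponent of the activation barrier. To our knowledge, such a transition has not been proved before for a finite-dimensional system with pair interactions and no disorder.

We consider a periodic cubic lattice with $V=L^3$ sites. Each site is empty ($s_x=0$) or holds a particle of one of two species ($s_x=\pm1$). A particle is a pair $a=(x_a,e_a)$ of a site and a sign, and a configuration is a set $X$ of particles. The Gibbs measure is
\begin{equation}
\pi(X)=\frac1Z\Big(\frac z2\Big)^{|X|}e^{-\beta H},\qquad
H=\frac12\sum_{x,y}K(x-y)s_xs_y,\qquad
K(x)=\chi\Big(\frac x\ell\Big)\frac{\sin k_0|x|}{k_0|x|}.
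\label{model}
\end{equation}
Here $k_0\ge2$ is fixed. The cutoff $\chi$ is the self-convolution of a smooth nonnegative radial function supported in $|x|<1/2$, normalized by $\chi(0)=1$. The terms $x=y$ only shift the chemical potential. The activity $z$ is the single small parameter, and we set
\begin{equation}
\lambda=\ln\frac1z,\qquad \beta=\frac\lambda T,\qquad
\ell=\Big\lceil\frac{\lambda^3}z\Big\rceil,\qquad
\N=z\ell^3,\qquad n=\big\lfloor z^{-2}\lambda^{-8}\big\rfloor .
\label{scales}
\end{equation}
Thus the pair potential is $\pm\lambda K$ and the temperature is $T$. An interaction volume contains about $\N$ particles, and $n\simeq\lambda^{-17}\N$. We fix $T>0$ and take $z$ sufficiently small. Constants $C,c>0$ depend only on $T$, $k_0$ and $\chi$, and all estimates are uniform in $L\ge6\ell$.

Below, $\Lambda$ denotes a cube of side $\ell$ and $\Lambda^+$ the concentric cube of side $3\ell$. Two replicas are compared through their overlap and through a local metric,
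\begin{equation}
q(X,X')=\frac{|X\cap X'|}{zV},\qquad
d(X,X')=\max_\Lambda\,|(X\triangle X')\cap\Lambda| ,
\end{equation}
where $\triangle$ is the symmetric difference. A {\it coupling} is any joint law of $(X,X')$ in which each replica has the law $\pi$.

We study two reversible dynamics. In the {\it heat-bath} dynamics each site is resampled at rate one from its conditional law. In the {\it hopping} dynamics, which conserves both species, each nearest-neighbour bond is chosen at rate one and its two values are exchanged with probability $\pi_{\rm new}/(\pi_{\rm old}+\pi_{\rm new})$. With the density $\rho=\langle s_x^2\rangle$, the equilibrium correlator is $\Phi(t)=\langle s_x(0)s_x(t)\rangle/\rho$. We shall prove the following four statements, in which
\begin{equation}
T_A=1/2 .
\end{equation}

(A) {\it At every $T$ the density is $\rho=z[1+O(\lambda^{-1/2})]$, and the entropy per particle has the ideal value $\lambda+1+\ln2+O(\lambda^{-1/2})$. The pair correlation function is at most $1+O(\lambda^{-1/2})$ at all distances.}

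(B) {\it For $T<T_A$ every coupling satisfies}
\begin{equation}
\Pb\{2n\le d(X,X')\le10n\}\le2Ve^{-n/\lambda}.
\label{gap}
\end{equation}
{\it If $V\le e^{n/(4\lambda)}$, there is a set $G$ with $\pi(G)\ge1-e^{-n/(2\lambda)}$ which splits into states, with $d<2n$ within a state and $d>10n$ between states. Within a state $q=1-o(1)$, while independent replicas have $q=o(1)$ with probability tending to one. The complexity is $\Sigma=[1+o(1)]\lambda zV$. For $T>T_A$ no set of this weight splits in this way.}

(C) {\it For $T>T_A$ the heat-bath dynamics has $|\Phi(t)-e^{-t}|\le Cz^c$ for all $t$. The hopping dynamics has $\Phi(t)\le C\lambda^{-1/2}$ for $t\ge\ell^C$.}

(D) {\it For $T<T_A$ both dynamics have $\Phi(t)\ge1-C\lambda^{-17}$ for $\ln t\le\ell^2\lambda^{-16}$. The heat-bath dynamics has $\Phi(t)\le C\lambda^{-1/4}$ for $\ln t\ge\ell^2\lambda^6$.}

The value of $T_A$ has a simple heuristic meaning. We shall find that the total field is small even at the positions of the particles, so that removing a particle leaves a well of depth one. A Gaussian field of variance $1/\beta$ produces such wells spontaneously, with density $e^{-\beta/2}=z^{1/(2T)}$. They outnumber the particles precisely when $T>1/2$. This is the counting familiar from the random energy model \cite{REM}. The main difficulty is to exclude collective rearrangements below this temperature.

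We start with the properties of the potential. The kernel $K$ is positive semidefinite, being a product of two such kernels. It has $K(0)=1$, vanishes for $|x|\ge\ell$, and obeys
\begin{equation}
|K(x)|\le\frac1{2|x|},\qquad \frac1V\sum_k\hat K(k)^{1/2}\le C\ell^{-1/2}.
\label{K}
\end{equation}
To check the second bound, note that the continuum transform of $K$ is the uniform measure on the sphere $|k|=k_0$, convolved with a rapidly decreasing function of width $1/\ell$. By Poisson summation, $\hat K(k)\le C\ell[1+\ell\delta(k)]^{-4}$, where $\delta(k)$ is the distance from the sphere modulo $2\pi\mathbb Z^3$. For $j\ge1$ the fraction of wave vectors with $\delta(k)\le j/\ell$ is at most $Cj/\ell$, and a dyadic sum gives eq.~(\ref{K}).

Choose unit vectors $\phi_x\in\mathbb R^V$ with $\phi_x\cdot\phi_y=K(x-y)$, and write $\phi_a=e_a\phi_{x_a}$. With $h=\sum_{a\in X}\phi_a$ we have $H=|h|^2/2$, and $h_x=\phi_x\cdot h$ is the self-generated field at $x$. Let $\Psi$ have independent centred Gaussian components of variance $\beta$, and put $\psi_x=\phi_x\cdot\Psi$. Since $e^{-\beta|h|^2/2}=\E_\Psi e^{i\Psi\cdot h}$, the $\psi$-representation reads
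\begin{equation}
Z=\E_\Psi\prod_x(1+z\cos\psi_x).
\label{psi}
\end{equation}
Its weight is {\it positive}. The next two bounds adapt standard consequences of this fact for charge-symmetric gases \cite{FP,Kennedy}.

Let $U$ be a set of particles on distinct sites, and let $g$ be any vector. Completing the square gives
\[
Z\big\langle1_{U\subset X}\,e^{\beta g\cdot h}\big\rangle
=e^{\beta|g|^2/2}\Big(\frac z2\Big)^{|U|}
\E_\Psi\Big[e^{i\Psi\cdot(\sum_{a\in U}\phi_a-g)}\prod_{x\notin U}(1+z\cos\psi_x)\Big].
\]
Each missing factor of the product is at least $1-z$. Dropping the phase, we obtain the {\it basic inequality}
\begin{equation}
\big\langle1_{U\subset X}\,e^{\beta g\cdot h}\big\rangle
\le\Big(\frac z{2-2z}\Big)^{|U|}e^{\beta|g|^2/2}\le z^{|U|}e^{\beta|g|^2/2}.
\label{basic}
\end{equation}
In this sense the system is dominated by an ideal gas together with an independent Gaussian random field.

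Next, $1+z\cos\psi\ge(1+z)e^{-z\psi^2}$ for small $z$. Let $\pi_0$ be the ideal gas, given by eq.~(\ref{model}) with $H=0$, and let $\KL$ denote relative entropy. Gaussian integration, eq.~(\ref{K}) and $\ln(1+y)\le\sqrt y$ give
\begin{equation}
\KL(\pi\|\pi_0)+\beta\langle H\rangle=-\ln\frac Z{(1+z)^V}
\le\frac12\sum_k\ln[1+2\beta z\hat K(k)]\le\frac{CzV}\lambda .
\label{free}
\end{equation}
Both terms on the left are nonnegative. Relative entropy with respect to a product measure is superadditive. Packing the lattice with translates of a cube $B$ of side at most $L/2$, we find for the marginals on $B$
\begin{equation}
\KL(\pi_B\|\pi_{0,B})\le Cz|B|/\lambda .
\label{local}
\end{equation}
For a single site, the inequality $\sum(\sqrt P-\sqrt Q)^2\le\KL(P\|Q)$ now gives the density in (A). The entropy equals $\rho V\ln(2/z)+V\ln(1+z)-\KL(\pi\|\pi_0)$, and the pair correlation is bounded by eq.~(\ref{basic}) with $|U|=2$ and $g=0$. This proves (A).

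We now turn to two replicas, with $T<1/2$. We claim that for every coupling and every cube $\Lambda$
\begin{equation}
\Pb\big\{d(X,X')\le10n,\ |(X\setminus X')\cap\Lambda|\ge n\big\}\le e^{-n/\lambda}.
\label{localgap}
\end{equation}
Summing over cubes and over the two orders of the replicas then gives eq.~(\ref{gap}). Suppose that eq.~(\ref{localgap}) fails, and condition on the event in it. Until the claim is proved, $\E$ refers to this conditional law, under which each replica has a law bounded by $e^{n/\lambda}\pi$. Put $\eta=\lambda^{-1/3}$ and $r=\lambda^2$. We reach a contradiction in four steps.

{\it First}, we convert eq.~(\ref{basic}) into an entropy inequality. Let $W$ be any discrete random variable defined jointly with $X$, with law $p$ and Shannon entropy $\Ent(W)$. Let the vector $g$ and the set $U$ be functions of $W$, with $U\subset X$ almost surely. The joint probability of $(W,X)$ is at most $e^{n/\lambda}\pi(X)$, so eq.~(\ref{basic}) gives
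\[
\E\big[p(W)\,z^{-|U|}e^{\beta g\cdot h-\beta|g|^2/2}\big]\le e^{n/\lambda}.
\]
By Jensen's inequality,
\begin{equation}
\beta\,\E\,g\cdot h+\lambda\,\E|U|\le\Ent(W)+\frac\beta2\,\E|g|^2+\frac n\lambda .
\label{ent}
\end{equation}
The same holds for $X'$ and its field $h'$. We shall also use Gibbs' inequality for a random set,
\begin{equation}
\Ent(U)\le\E|U|\,\ln(1/\zeta)+\ln\sum\nolimits_U\zeta^{|U|},\qquad\zeta>0,
\label{gibbs}
\end{equation}
where the sum runs over the possible values of $U$.

{\it Second}, we set aside dense clusters. Divide $\Lambda^+$ into cells by a grid of spacing $\lfloor z^{-1/3}\rfloor$. Let $U_1$ consist of the particles of $X\cap\Lambda^+$ that have another one within distance $2r$. Let $U_2$ consist of those whose cell holds more than $\lambda$ particles of $X$. We call the particles of $U_1\cup U_2$ {\it crowded}, and use the same definition in $X'$.

A graph without isolated vertices can be covered by disjoint stars, each with at least one leaf. Applying this to $U_1$, and counting cell by cell for $U_2$, we get
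\begin{align*}
\sum_{U_1}(ez)^{|U_1|}&\le\Big(1+ez\big[(1+ez)^{Cr^3}-1\big]\Big)^{C\ell^3}\le e^{C\ell^3z^2r^3},\\
\sum_{U_2}(ez)^{|U_2|}&\le\Big(1+\sum_{j>\lambda}\frac{(2e)^j}{j!}\Big)^{Cz\ell^3}\le e^{C\ell^3z^2}.
\end{align*}
Both exponents are much smaller than $n/\lambda$. Equation (\ref{ent}) with $W=U=U_i$ and $g=0$, together with eq.~(\ref{gibbs}) at $\zeta=ez$, gives $\E|U_i|\le2n/\lambda$.

The set $(X\triangle X')\cap\Lambda^+$ has at most $270n$ particles. Let $J$ be the list of those that are crowded in their own replica, with their replica labels, and let $D$ be the set of the others. Put $S=D\cap X\cap\Lambda$, $m=|S|$ and $M=\E m$. Listing one particle costs entropy $C\lambda$, so
\begin{equation}
M\ge n-Cn/\lambda,\qquad\Ent(J)\le C\lambda(\E|J|+1)\le Cn .
\label{M}
\end{equation}
Within distance $r$ of $a\in S$ there is at most one other particle of $D$, and it belongs to $X'$. We call it the partner of $a$; it represents a short hop. Different particles of $S$ have different partners. Let $S'$ be the set of partners, and put $M'=\E|S'|\le M$.

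A ball of radius $R$ holds at most $C\min\{n,\lambda+\lambda zR^3\}$ particles of $D$. Summing eq.~(\ref{K}) over dyadic shells gives, for every site $y$,
\begin{equation}
\sum_{b\in D:\ |x_b-y|>r}K(x_b-y)^2\le C\lambda r^{-2}+Cn^{1/3}(\lambda z)^{2/3}\le\kappa,\qquad\kappa=C\lambda^{-2}.
\label{kappa}
\end{equation}

{\it Third}, we construct a direction in which the two fields must differ. For this we use the pinning argument of refs.~\cite{pin}. Given the replicas, draw $a_1,\dots,a_k$ and $b'$ uniformly from $S$, and $b$ uniformly from $D$, all independently, with $k=\lceil\eta n\rceil$. Draws from an empty set take a dummy value, and the case $m=0$ contributes zero below. Let $Y_j=(m,|D|,J,a_1,\dots,a_j)$. The chain rule for mutual information gives
\[
\sum_{j=0}^{k-1}I(a_{j+1};b,b'\,|\,Y_j)\le\Ent(b,b')\le C\lambda .
\]
Hence for some $j$ the variables $Y=Y_j$ and $a=a_{j+1}$ satisfy
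\begin{equation}
I(a;b,b'\,|\,Y)\le\frac{C\lambda}{\eta n},\qquad\Ent(Y)\le C\eta\lambda n .
\label{pinned}
\end{equation}

The variable $Y$ cannot locate many particles. Let $A$ be a set of at most $Cnr^3$ possible particles determined by $Y$, and let $U=X\cap A$. Equation (\ref{gibbs}) at $\zeta=\sqrt z$ gives $\Ent(U|Y)\le\frac12\lambda\E|U|+n$. Equation (\ref{ent}) with $W=(Y,U)$ and $g=0$, applied to each replica, then yields
\begin{equation}
\E|X\cap A|+\E|X'\cap A|\le C\eta n .
\label{locate}
\end{equation}
By conditioning, this remains true if $A$ also depends on independent randomness.

Write $v_a=\phi_a$ for $a\in X\setminus X'$ and $v_a=-\phi_a$ for $a\in X'\setminus X$. Let $v_S$ and $v_D$ be the sums of these vectors over $S$ and $D$. Our test vector is
\begin{equation}
g=v_S-\E[v_S|Y].
\end{equation}
It is a combination of the $\phi_x$ with $x\in\Lambda$, so particles outside $\Lambda^+$ do not contribute to $g\cdot(h-h')$. The particles of $J$ contribute zero on average, because $Y$ determines $J$. Let $(\bar S,\bar a)$ be a copy of $(S,a)$, drawn from its conditional law given $Y$ with fresh randomness. Then
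\begin{equation}
\E[g\cdot(h-h')|Y]=\E[g\cdot v_D|Y]
=m|D|\,\big(\E[v_a\cdot v_b|Y]-\E[v_{\bar a}\cdot v_b|Y]\big).
\label{cov}
\end{equation}
We split each scalar product into a far part $f$, for which the two sites are more than $r$ apart, and a near part.

Let $P$ and $\bar P$ be the laws of $(a,b)$ and $(\bar a,b)$ given $Y$. Since $b$ is uniform in $D$, eq.~(\ref{kappa}) bounds the mean of $f^2$ by $\kappa/|D|$ under both. Writing $P-\bar P=(\sqrt P-\sqrt{\bar P})(\sqrt P+\sqrt{\bar P})$ and using the Cauchy--Schwarz inequality, we get
\[
\Big|\sum(P-\bar P)f\Big|\le2\big[\kappa\,\KL(P\|\bar P)/|D|\big]^{1/2}.
\]
The mean of $\KL(P\|\bar P)$ is $I(a;b|Y)$. By eq.~(\ref{pinned}), the far part therefore contributes at most $Cn(\kappa\lambda/\eta)^{1/2}\le C\eta n$ in modulus to the mean of eq.~(\ref{cov}).

In the near part of the first term, each particle of $S$ contributes $1$ with itself. With its partner it contributes at least $-1/2$, by eq.~(\ref{K}); if the two share a site, their signs are opposite and the contribution is $+1$. In the near part of the second term, each particle of $D$ is within distance $r$ of at most one particle of $\bar S$. This part is therefore bounded by eq.~(\ref{locate}), with $A$ the $r$-neighbourhood of $\bar S$. The same calculation with $(S,b')$ in place of $(D,b)$ has no partners and gives $\E|g|^2$. As a result,
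\begin{equation}
\E\,g\cdot(h-h')\ge M-\tfrac12M'-C\eta n,\qquad\E|g|^2\le M+C\eta n .
\label{lower}
\end{equation}

{\it Fourth}, we show that two equilibrium fields cannot differ by this much. By counting and concavity,
\[
\Ent(S|Y)\le M\ln\frac{2e\ell^3}M\le\lambda M+Cn\ln\lambda,\qquad
\Ent(S'|S)\le M\ln(Cr^3).
\]
Thus $W=(Y,S,S')$ has entropy at most $\lambda M+C\eta\lambda n$, and it determines $g$. Apply eq.~(\ref{ent}) to $X$, with $U=S$ and the vector $\sqrt\eta\,g$. The terms $\lambda M$ cancel, and we obtain
\begin{equation}
\E\,g\cdot h\le C\sqrt\eta\,n .
\label{up1}
\end{equation}
Now apply it to $X'$, with $U=S'$ and the vector $-\theta g$, where $\theta=\sqrt{2T}$. This gives
\begin{equation}
-\E\,g\cdot h'\le\frac T\theta(M-M')+\frac\theta2M+C\eta n
=\sqrt{2T}\,\big(M-\tfrac12M'\big)+C\eta n .
\label{up2}
\end{equation}
Equations (\ref{lower})--(\ref{up2}) combine into
\begin{equation}
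\big(1-\sqrt{2T}\big)\big(M-\tfrac12M'\big)\le C\sqrt\eta\,n .
\end{equation}
But $M-M'/2\ge M/2\ge n/3$ by eq.~(\ref{M}). For $T<1/2$ and small $z$ this is a contradiction, and eqs.~(\ref{localgap}) and (\ref{gap}) are proved.

We can now construct the states, assuming $V\le e^{n/(4\lambda)}$. Consider symmetric weights $\omega(X,X')\ge0$, supported on pairs with $2n\le d\le10n$ and subject to $\sum_{X'}\omega(X,X')\le\pi(X)$. Choose them with maximal total mass. Placing the remaining probability on the diagonal produces a coupling, so this mass is at most $2Ve^{-n/\lambda}$. The configurations for which the constraint is saturated have no more weight than this, and we discard them. By maximality, no two remaining configurations have $2n\le d\le10n$.

We also discard configurations whose particle number differs from $zV$ by more than $\eta zV$. Equation (\ref{free}) gives $\pi\le e^{CzV/\lambda}\pi_0$, so by the Chernoff bound their weight is at most $2e^{CzV/\lambda-c\eta^2zV}\le e^{-n/\lambda}$. What is left is $G$, and it has the weight stated in (B). By the triangle inequality, $d<2n$ is an equivalence relation on $G$. Its classes are the states.

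Averaging over cubes shows that two configurations in one state have $|X\triangle X'|\le2nV/\ell^3=o(zV)$, and hence $q=1-o(1)$. On the other hand, by eq.~(\ref{basic}) an equilibrium configuration shares at least $j$ particles with a given $X\in G$ with probability at most $2^{|X|}z^j$. Taking $j=\lceil2zV/\lambda\rceil$ shows that independent replicas have $q=o(1)$. Taking $j=[1-o(1)]zV$ shows that each state has a normalized weight $p_\alpha\le e^{-[1-o(1)]\lambda zV}$. Since $G$ has at most $e^{[1+o(1)]\lambda zV}$ elements,
\begin{equation}
\Sigma=-\sum_\alpha p_\alpha\ln p_\alpha=[1+o(1)]\,\lambda zV .
\end{equation}
This is the 1-RSB structure with $q_0=0$ and $q_1=1$. The break point $x_c=1-\sum_\alpha p_\alpha^2$ tends to one.

Because eq.~(\ref{localgap}) holds for {\it every} coupling, it applies to one system at two different times. Let $T<1/2$ and $t_1=e^{n/(8\lambda)}$, and fix $\Lambda$. Let $\Omega$ be a cube of side $R=\lceil\ell^5t_1\rceil$ centred on $\Lambda$, or the whole lattice if $L\le R$. Run either dynamics from equilibrium, but perform only the updates inside $\Omega$.

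Each update preserves $\pi$. Hence the initial configuration and the one after $j$ updates form a coupling. An update changes $d$ by at most $4$, so the interval $[2n,10n]$ cannot be jumped. At most $CR^3$ cubes meet $\Omega$. The number of updates up to time $t_1$ has mean at most $3R^3t_1$ and is independent of the sequence of configurations. The probability that the distance from the initial configuration reaches $2n$ by time $t_1$ is therefore at most
\[
CR^6t_1e^{-n/\lambda}\le C\ell^{30}e^{-n/(8\lambda)} .
\]

We compare with the full dynamics by the usual finite-speed argument \cite{Martinelli}. Drive both processes with the same clocks and random numbers. A discrepancy can reach $\Lambda$ only through a chain of at least $j=\lceil R/(8\ell)\rceil$ successive updates, each within distance $2\ell$ of the next. The expected number of chains of this length ending in $\Lambda$ before $t_1$ is at most $(C\ell^3t_1)^j/j!\le(C/\ell)^j$. Both error probabilities are $o(\ell^{-3})$. For $t\le t_1$ and any volume, it follows that
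\begin{equation}
1-\Phi(t)=\frac{\langle[s_x(0)-s_x(t)]^2\rangle}{2\rho}
\le\frac{\E|(X_0\triangle X_t)\cap\Lambda|}{\rho\ell^3}\le\frac{3n}{\rho\ell^3}\le C\lambda^{-17}.
\label{arrest}
\end{equation}
Since $\ln t_1\ge\ell^2\lambda^{-16}$, this is the first part of (D).

Now let $T>1/2$. If $x$ is occupied, the weight of the configuration relative to the one with $x$ emptied is $w_x=(z/2)e^{\beta/2-\beta s_xh_x}$. Put $\vartheta=\min\{1,T-1/2\}$ and use $\min\{1,w\}\le w^\vartheta$. Equation (\ref{basic}) gives
\begin{equation}
\big\langle s_x^2\min\{1,w_x\}\big\rangle
\le2z\,e^{-\beta\vartheta(T-1/2)+\beta\vartheta^2/2}\le2z^{1+\gamma},\qquad\gamma=\frac{\vartheta^2}{2T}.
\label{loose}
\end{equation}
Let $p_\pm$ be the probabilities of $s_x=\pm1$ given the other sites, and let $\mu=p_+-p_-$. Then $\langle\mu^2\rangle\le\sum_\pm\langle p_\pm^2\rangle=\sum_\pm\langle1_{s_x=\pm1}\,p_\pm\rangle$, which is bounded by eq.~(\ref{loose}). The heat-bath generator acts as $\mathcal Ls_x=\mu-s_x$. Reversibility and the Cauchy--Schwarz inequality give $|\Phi'+\Phi|\le(\langle\mu^2\rangle/\rho)^{1/2}\le Cz^{\gamma/2}$, and integration proves the first part of (C).

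This also completes (B). If $G$ existed for $T>1/2$, the heat-bath process would stay in one state up to time $1$, except with probability $(1+V)e^{-n/(2\lambda)}$. As in eq.~(\ref{arrest}), $\Phi(1)$ would tend to $1$ instead of $1/e$.

For the two remaining bounds we use, for a cube $B$, the vector $F=(e^{t\mathcal L}s_x)_{x\in B}$. With $\mathcal E$ the Dirichlet form, the spectral theorem gives
\begin{equation}
\rho|B|\,\Phi(t)=\sum_{x\in B}\langle s_xF_x\rangle,\qquad
\langle|F|^2\rangle\le\rho|B|,\qquad\mathcal E(F)\le\rho|B|/t .
\label{spec}
\end{equation}

For hopping at $T>1/2$, take $B$ of side $\lfloor(\lambda z)^{-1/3}\rfloor$, so that $u=z|B|\simeq1/\lambda$. Let $\mathcal A$ be the event that $B$ holds exactly one particle and that the field of the outside particles is at most $1+\sqrt{2T}$ in modulus throughout $B$. If $x\in B$ is occupied and $\mathcal A$ fails, then either a second site of $B$ is occupied or $|h_y|>\sqrt{2T}$ for some $y\in B$. Equation (\ref{basic}) and the exponential Markov inequality give $\sum_{x\in B}\langle1_{\mathcal A^c}s_x^2\rangle\le8u^2$.

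Let $\Pi$ be the conditional expectation given the outside configuration and the number of particles of each species in $B$. On $\mathcal A$ the particle sits at $x$ with probability $w_x/w_B$. Here $w_x$ is its weight at $x$ relative to the empty cube, and $w_B=\sum_{y\in B}w_y$. Comparison with the empty cube shows that $\mathcal A\cap\{w_B\le u^2\}$ has probability at most $2u^2$. By eq.~(\ref{loose}),
\[
\sum_{x\in B}\big\langle1_{\mathcal A}(\Pi s_x)^2\big\rangle
=\sum_{x\in B}\big\langle1_{\mathcal A}s_x^2\,w_x/w_B\big\rangle\le2u^2+2z^\gamma/u\le3u^2 .
\]
On $\mathcal A$, all hopping rates and stationary probabilities of the particle in $B$ exceed $z^C$. Hence $\langle1_{\mathcal A}|F-\Pi F|^2\rangle\le z^{-C}\mathcal E(F)$. Inserting $s_x=1_{\mathcal A^c}s_x+1_{\mathcal A}\Pi s_x+1_{\mathcal A}(s_x-\Pi s_x)$ in eq.~(\ref{spec}) and applying the Cauchy--Schwarz inequality gives $\Phi(t)\le C\sqrt u+z^{-C}t^{-1/2}$. This completes (C).

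It remains to show that the glass does relax by activation. Consider the heat-bath dynamics at any $T$. Take $B=\Lambda$, and let $\Pi$ now be the conditional expectation given the configuration outside $\Lambda$. The conditional law depends only on the sites of $\partial=\Lambda^+\setminus\Lambda$. Pinsker's inequality, superadditivity and eq.~(\ref{local}) give
\[
\sum_{x\in\Lambda}\langle(\Pi s_x)^2\rangle\le2\,\KL(\pi_{\Lambda^+}\|\pi_{0,\Lambda^+})\le C\N/\lambda .
\]
Thus the boundary does not fix the particles in a cavity of size $\ell$. By eq.~(\ref{spec}),
\begin{equation}
\Phi(t)\le C\lambda^{-1/2}+C\big[\langle|F-\Pi F|^2\rangle/\N\big]^{1/2}.
\label{cavity}
\end{equation}

We bound the last term by the method of canonical paths \cite{JS}. For a set $A$ of sites put $h_A=\sum_{x\in A}s_x\phi_x$. For $x\ne y$, the correlation $\langle s_xs_y\rangle$ is the mean of $-\xi_x\xi_y$ under the normalized weight of eq.~(\ref{psi}), where $\xi_x=z\sin\psi_x/(1+z\cos\psi_x)$. Since $K$ is positive semidefinite, $\langle|h_A|^2\rangle\le(\rho+4z^2)|A|$. Call $X$ regular if $|X\cap\Lambda|$, $|h_\Lambda|^2$ and $|h_\partial|^2$ are all at most $\lambda\N$. By Markov's inequality, irregular configurations have probability at most $C/\lambda$.

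Starting from a regular $X$, we remove the particles in $\Lambda$ one at a time, ending at a configuration $X^0$. At each step we choose a particle with $\phi_a\cdot h_\Lambda\ge0$. One exists because these numbers sum to $|h_\Lambda|^2$, and its removal raises $|h_\Lambda|^2$ by at most one. Along the path, $H-H(X^0)=|h_\Lambda|^2/2+h_\Lambda\cdot h_\partial$ is therefore $O(\lambda\N)$. This remains so if one further site of $\Lambda$ is changed.

All these configurations have weights within a factor $e^{C\lambda^2\N}$ of $\pi(X)$. Each step thus enters the Dirichlet form with a coefficient of at least $e^{-C\lambda^2\N}\pi(X)$. A path has at most $\lambda\N$ steps, and a given step is used by at most $(2\ell^3+1)^{\lambda\N}\le e^{C\lambda^2\N}$ paths. Consequently
\begin{equation}
\big\langle1_{\rm regular}\,|F(X)-F(X^0)|^2\big\rangle\le e^{C\lambda^2\N}\mathcal E(F).
\label{paths}
\end{equation}

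Now $\langle|F-\Pi F|^2\rangle=\frac12\E|F(X)-F(\tilde X)|^2$, where $\tilde X$ is obtained from $X$ by resampling $\Lambda$. If both are regular, we pass through their common $X^0$ and use eq.~(\ref{paths}). For the other pairs, Jensen's inequality and eq.~(\ref{basic}) give $\langle|F|^4\rangle\le\langle|X\cap\Lambda|^2\rangle\le C\N^2$. By the Cauchy--Schwarz inequality they contribute at most $C\N\lambda^{-1/2}$. Equation (\ref{cavity}) becomes
\begin{equation}
\Phi(t)\le C\lambda^{-1/4}+e^{C\lambda^2\N}t^{-1/2}.
\end{equation}
Since $\lambda^2\N\simeq\lambda^5\ell^2$, this completes (D). If the heat-bath relaxation time $\tau$ is defined by $\Phi(\tau)=1/e$, we have shown that
\begin{equation}
\tau\to1\quad(T>T_A),\qquad\ln\tau=\ell^{2+o(1)}\quad(T<T_A).
\end{equation}

Let us compare these results with the earlier approaches. In ref.~\cite{RV} the Gaussian random field comes from the trial Hamiltonian, and the relation of the VP to the metastable states is an assumption. Here the random field enters through the inequality (\ref{basic}), and the states are constructed from the Gibbs measure itself. No restriction to a supercooled branch is needed, since (A) shows that the true equilibrium state is disordered. It was also observed in ref.~\cite{RV} that the glass disappears for interactions of infinite range. Our range diverges, but the potential keeps oscillating on the lattice scale, so long range alone does not remove the glass. The potential suppresses fluctuations on a shell of wave vectors and is in this respect related to the stealthy potentials \cite{TZS}. The use of a forbidden range of distances to define states is taken from the study of random models \cite{shatter,GZ}. There the gap is obtained by averaging over the disorder, while here it follows from the positional entropy of the particles.

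The results have definite limits. The transition is sharp only as $z\to0$ with the scaling (\ref{scales}), and the point $T=T_A$ is not treated. The global decomposition in (B) requires $\ln V\le n/(4\lambda)$, although eq.~(\ref{localgap}) and the dynamical statements hold in every volume. The proofs use both the lattice and the symmetry between the species, so they do not cover a one-component continuum liquid. We make no claim about a Kauzmann transition with $x_c<1$. Finally, the arrest temperature is that of the actual dynamics, and we have not examined whether the mode coupling approximation reproduces it.

In summary, an explicit three-dimensional pair potential without quenched disorder has a discontinuous glass transition at $T_A=1/2$. At this temperature exponentially many separated states appear, while the density and the entropy keep their ideal values. Both conserving and non-conserving dynamics are arrested at the same point. Below it the heat-bath relaxation is activated, with a barrier $\ell^{2+o(1)}$.

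\end{document}
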